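\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.4in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}

\title{Conformal maps, cross-ratios, and Liouville's theorem at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Liouville's theorem for the spheres at infinity of closed negatively curved manifolds of dimension at least three: a homeomorphism between domains whose metric dilatation is $1$ at every point is the restriction of a M\"obius map. No differentiability or equivariance is assumed. Unless both manifolds are locally symmetric, we show that the same conclusion holds whenever the dilatation is close enough to $1$. It follows in that case that the two spheres are locally conformally equivalent only if the manifolds have finite covers with proportional marked length spectra.
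\end{abstract}

\maketitle

\section{Introduction}

We pursue two related aims. The first is to carry Liouville's theorem on conformal maps from the round sphere over to the sphere at infinity of an arbitrary closed negatively curved manifold. The second is to show that variable curvature makes the theorem stronger: there is then no quasiconformal map of small dilatation other than a M\"obius map.

We begin with notation. Throughout, $M$ and $N$ are closed connected smooth Riemannian manifolds of dimension $n+1\geq 3$ with sectional curvature at most $-1$. Their universal covers are $X$ and $Y$, with deck groups $\Gamma$ and $\Lambda$. We write $A\lesssim B$ if $A\le CB$ for a constant $C$ depending only on $M$ and $N$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The Gromov product $(\cdot|\cdot)_x$ extends continuously to $\bar X=X\cup\p X$. Bourdon \cite{Bo95} showed that
\[
\rho_x(\xi,\eta)=e^{-(\xi|\eta)_x}
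\]
is a metric on the $n$-sphere $\p X$. We fix $o\in X$, write $\rho=\rho_o$, and fix such a metric $\rho'$ on $\p Y$.

\begin{defn}
A homeomorphism $F:\p X\to\p Y$ is \emph{M\"obius} if it preserves the cross-ratio
\[
\frac{\rho(\xi,\eta)\rho(\xi',\eta')}{\rho(\xi,\eta')\rho(\xi',\eta)}
\]
of any four distinct points. This does not depend on the basepoints. We write $\M$ for the set of M\"obius maps $\p X\to\p Y$ and $\G$ for the group of M\"obius maps of $\p X$ onto itself. Both carry the topology of uniform convergence.
\end{defn}

\begin{defn}
Let $f$ be a homeomorphism from an open set $U\subset\p X$ onto an open subset of $\p Y$. Its \emph{dilatation} at $\xi\in U$ is
\[
H_f(\xi)=\limsup_{r\to0}\frac{\sup\{\rho'(f\xi,f\eta):\eta\in U,\ \rho(\xi,\eta)\le r\}}{\inf\{\rho'(f\xi,f\zeta):\zeta\in U,\ \rho(\xi,\zeta)\ge r\}}.
\]
We call $f$ \emph{$K$-quasiconformal} if $H_f\le K$ on $U$, and \emph{conformal} if this holds with $K=1$.
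\end{defn}

Rescaling $M$ or $N$ raises $\rho$ or $\rho'$ to a power. This has no effect on conformality and at most raises $H_f$ to a fixed power. We may therefore assume, and will from now on, that \emph{$M$ and $N$ have the same volume entropy}. Equivalently, $\rho$ and $\rho'$ have the same Hausdorff dimension \cite{Bo95}.

M\"obius maps are conformal. Liouville's theorem is the converse. For the round sphere, with no smoothness assumed, it is due to Gehring \cite{Ge62} and Reshetnyak \cite{Re67}. For the other symmetric spaces of rank one it follows from work of Kor\'anyi and Reimann \cite{KR85}, Pansu \cite{Pa89b}, and Capogna and Cowling \cite{CC06}; see also \cite{CO15}. Bourdon and Pajot \cite{BP00} proved an analogue for right-angled Fuchsian buildings. These proofs depend on the presence of many rectifiable curves in the boundary, which are not available for $\rho$ in general.

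Quasiconformal geometry on $\p X$ in variable curvature goes back to Pansu \cite{Pa89a}. Bourdon \cite{Bo95} treated conformal maps that are equivariant for the deck groups. Biswas \cite{Bi15} studied conformal maps having a derivative, and expressed their failure to be M\"obius through an integrated Schwarzian. To our knowledge, whether conformal maps are necessarily M\"obius has remained open beyond the locally symmetric case. Our first theorem answers this.

\begin{thm}\label{liouville}
Every conformal homeomorphism from a connected open subset of $\p X$ onto an open subset of $\p Y$ is the restriction of a M\"obius map $\p X\to\p Y$.
\end{thm}

The round sphere has many non-M\"obius maps of small dilatation. Our second theorem shows that this cannot happen outside the symmetric spaces.

\begin{thm}\label{gap}
Suppose that $M$ and $N$ are not both locally symmetric. Then there is $K=K(M,N)>1$ such that every $K$-quasiconformal homeomorphism from a connected open subset of $\p X$ onto an open subset of $\p Y$ is the restriction of a M\"obius map $\p X\to\p Y$.
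\end{thm}

Thus an arbitrarily small piece of the sphere at infinity carries global information about the manifold.

\begin{cor}\label{commensurable}
Let $M$, $N$, and $K$ be as in Theorem \ref{gap}. If some nonempty open subset of $\p X$ is $K$-quasiconformally homeomorphic to an open subset of $\p Y$, then neither manifold is locally symmetric, and $M$ and $N$ have finite covers with the same marked length spectrum.
\end{cor}

The hypothesis of Theorem \ref{gap} enters through the following dichotomy.

\begin{prop}\label{discrete}
If $M$ is not locally symmetric then $\G$ is discrete and contains $\Gamma$ with finite index.
\end{prop}

Groups of this kind were studied by Furman \cite{Fu02}. The main point is to rule out $p$-adic subgroups. We do this using the relation between the cross-ratio and the symplectic form on the space of geodesics, an idea due to Otal \cite{Ot92} and developed by Hamenst\"adt \cite{Ha99}.

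\begin{rem}
Theorem \ref{liouville} fails for hyperbolic surfaces, since every diffeomorphism of the circle is conformal. It also needs the compact quotients. Changing the metric of hyperbolic space on a compact set gives a boundary map that is locally, but in general not globally, M\"obius \cite{Bi16}. Some bound on the dilatation is needed in Theorem \ref{gap}, since any isomorphism $\Gamma\to\Lambda$ induces a quasisymmetric boundary map. Our constant $K$ comes from compactness and is not explicit.
\end{rem}

Our arguments leave the case of large dilatation untouched.

\begin{ques}
Is every $K$-quasiconformal homeomorphism $\p X\to\p Y$ quasisymmetric, whatever the value of $K$?
\end{ques}

Section \ref{sec:visual} collects facts about visual metrics, including the magnification procedure familiar from Mostow rigidity and from \cite{BK02}. Proposition \ref{discrete} is proved in Section \ref{sec:group}. In Section \ref{sec:order} we identify the maps that arise by magnifying maps whose dilatation tends to $1$. Section \ref{sec:qs} gives the uniform estimate needed to take such limits. The main theorems are then deduced in Section \ref{sec:main} by a Baire category argument.

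\section{Visual metrics}\label{sec:visual}

\subsection{Definitions}
Let $b_\xi$ be the Busemann function of $\xi\in\p X$ that vanishes at $o$. For $\xi\ne\eta$ and $y\in X$ we have $b_\xi(y)+b_\eta(y)=2(\xi|\eta)_y-2(\xi|\eta)_o$. Hence
\begin{equation}\label{busemann}
b_\xi(y)+b_\eta(y)\ge-2(\xi|\eta)_o,
\end{equation}
with equality exactly when $y$ lies on the geodesic $\xi\eta$.

For $z\in\bar X$ and $x\in X$ define, on $\p X\setminus\{z\}$,
\begin{equation}\label{dzx}
d_{z,x}(\xi,\eta)=\exp\big((z|\xi)_x+(z|\eta)_x-(\xi|\eta)_x\big).
\end{equation}
This is continuous in all four variables. For $z\in X$ it equals $e^{|zx|}\rho_z$, where $|zx|$ is the distance in $X$. Passing to the limit, for $\omega\in\p X$ we obtain a proper unbounded metric $d_{\omega,x}$ on $\p X\setminus\{\omega\}\cong\R^n$. We call it a \emph{parabolic metric based at $\omega$}; compare \cite{Ha89}. It is locally biLipschitz to $\rho$, and
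\begin{equation}\label{scale}
d_{\omega,y}=e^{b_\omega(y)-b_\omega(x)}d_{\omega,x}.
\end{equation}

\begin{lem}\label{no extrema}
Let $\omega,w\in\p X$ be distinct. The function $h(\eta)=(\eta|\omega)_o-(\eta|w)_o$ has no local maximum or minimum, strict or not, on $\p X\setminus\{\omega,w\}$. The same therefore holds for $d(\cdot,w)$ when $d$ is a parabolic metric based at $\omega$.
\end{lem}

\begin{proof}
Fix $\eta$. Take $y$ on the geodesic $w\eta$, so that $y\notin\omega\eta$. Let $\eta'$ be the endpoint of the geodesic from $\omega$ through $y$. At $y$, inequality \eqref{busemann} is an equality for the pairs $(w,\eta)$ and $(\omega,\eta')$, and it is strict for $(\omega,\eta)$. Adding, we get
\[
(\omega|\eta)_o+(w|\eta')_o>(\omega|\eta')_o+(w|\eta)_o,
\]
that is, $h(\eta')<h(\eta)$. As $y\to\eta$ we have $\eta'\to\eta$, so $\eta$ is not a local minimum. Exchanging $\omega$ and $w$ excludes a local maximum. Finally, $d(\cdot,w)$ is a constant multiple of $e^h$.
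\end{proof}

\subsection{Magnification}
Consider a sequence of balls $B_{d_m}(\xi_m,r_m)$, where either each $d_m$ is parabolic, or $d_m=\rho$ and $r_m\to0$. Let $z_m\in\bar X$ be the point at which $d_m$ is based. There is $x_m$ on the geodesic $z_m\xi_m$ with $d_m/r_m=d_{z_m,x_m}$. Choose $\gamma_m\in\Gamma$ so that $\gamma_m^{-1}x_m$ stays in a compact set. Along a subsequence,
\[
\gamma_m^{-1}(z_m,x_m,\xi_m)\to(\omega,x,\xi),\qquad \omega\in\p X\setminus\{\xi\}.
\]
By \eqref{dzx} the metrics $\gamma_m^*d_m/r_m$ converge to $d_{\omega,x}$ uniformly on compact subsets of $E=\p X\setminus\{\omega\}$. For each $R$, their balls of radius $R$ about $\gamma_m^{-1}\xi_m$ eventually lie in a fixed compact subset of $E$. We refer to this procedure as \emph{magnifying} the balls.

\begin{lem}\label{connect}
There is $C_0>1$ such that the following hold for every parabolic metric $d$ and all $r>0$, and for $d=\rho$ and all $r<1/C_0$.
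\begin{enumerate}
\item An $r/2$-separated subset of $B(\xi,2r)$ has at most $C_0$ points.
\item If $d(\xi,\eta)=r$ then $\xi$ and $\eta$ are joined by a path in $B(\xi,C_0r)$.
\item Any two points at distance $r$ from $\xi$ are joined by a path in the annulus $\{r/C_0<d(\xi,\cdot)<C_0r\}$.
\item There is a topological square whose opposite sides are at distance at least $r/C_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Magnify a sequence of counterexamples. In the limit, $E\cong\R^n$ has compact closed balls, is locally path connected, and contains a square. Since $n\ge2$, both $E$ and $E\setminus\{\xi\}$ are path connected. Each statement thus holds in the limit with some constant, and it persists with a larger constant for large $m$. This is a contradiction.
\end{proof}

\subsection{M\"obius maps}
We use three elementary properties; see \cite{Bo95,Bi15}. First, each $F\in\M$ has a positive continuous \emph{derivative} $|F'|$ satisfying
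\[
\rho'(F\xi,F\eta)^2=|F'|(\xi)\,|F'|(\eta)\,\rho(\xi,\eta)^2 .
\]
Second, if three $\delta$-separated points have $\delta$-separated images, this formula bounds $|F'|$ above and below in terms of $\delta$. Hence:
\begin{quote}
$(*)$ A sequence in $\M$ that converges at three points to three distinct limits has a subsequence converging in $\M$.
\end{quote}
Third, let $d'$ be a parabolic metric based at $\omega'\in\p Y$, and put $w=F^{-1}\omega'$. Then $F$ is a similarity from any parabolic metric based at $w$ to $d'$. Conversely, every surjective similarity between parabolic metrics extends to a M\"obius map. If $d$ is $\rho$, or a parabolic metric not based at $w$, it follows from \eqref{dzx} that
\begin{equation}\label{pole}
d'(F\xi,F\eta)=j(\xi)j(\eta)d(\xi,\eta),\qquad j=\frac{c}{d(\cdot,w)},
\end{equation}
for some constant $c>0$.

\begin{lem}\label{identity}
Two M\"obius maps that agree on a nonempty open set are equal.
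\end{lem}

\begin{proof}
Let $u\in\G$ fix an open set $O$ pointwise. Then $|u'|=1$ on $O$, so for each $\xi$ the ratio $\rho(u\xi,\eta)/\rho(\xi,\eta)$ is independent of $\eta\in O\setminus\{\xi\}$. Lemma \ref{no extrema} forces $u\xi=\xi$.
\end{proof}

We call a map \emph{locally M\"obius} if near each point it agrees with an element of $\M$. By Lemma \ref{identity}, such a map agrees with a single element of $\M$ on each component of its domain.

\section{The M\"obius group}\label{sec:group}

The functions $b_\xi$ are $C^2$. Their Hessians depend continuously on the point and on $\xi$, and are at least the identity on $(\nabla b_\xi)^\perp$; see \cite{HI77,An67}. The map $\xi\mapsto\nabla b_\xi(o)$ identifies $\p X$ with the unit sphere of $T_oX$.

Let $\xi,\eta$ be the endpoints of a geodesic through $o$, and put $e=\nabla b_\xi(o)$. For $\xi'$ near $\xi$ and $\eta'$ near $\eta$, let $p(\xi')$ and $q(\eta')$ be the orthogonal projections of $\nabla b_{\xi'}(o)$ and $\nabla b_{\eta'}(o)$ to $e^\perp$. Then $p$ and $q$ are charts, and they are $1$-Lipschitz for the angle at $o$. Let $A$ be the Hessian of $b_\xi+b_\eta$ at $o$, restricted to $e^\perp$. Set $Q(v,v')=\langle A^{-1}v,v'\rangle$. We have $Q(v,v)\asymp|v|^2$.

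\begin{lem}\label{expansion}
As $p=p(\xi')$ and $q=q(\eta')$ tend to $0$ we have, uniformly in $\xi$,
\[
(\xi'|\eta')_o=\tfrac14Q(p+q,p+q)+o(|p|^2+|q|^2).
\]
\end{lem}

\begin{proof}
By \eqref{busemann} the minimum of $\Phi=b_{\xi'}+b_{\eta'}$ is $-2(\xi'|\eta')_o$, and it is attained along $\xi'\eta'$. This geodesic crosses $\exp_o(e^\perp)$ at a point $\exp_o v_0$ with $v_0\to0$. For $v\in e^\perp$ with $|v|\le\max\{|v_0|,|p+q|\}$, Taylor's formula gives
\[
\Phi(\exp_ov)=\langle p+q,v\rangle+\tfrac12(1+o(1))\langle Av,v\rangle .
\]
Since $A\geq2$, the minimum over these $v$ is $-\frac12(1+o(1))Q(p+q,p+q)$.
\end{proof}

\begin{lem}\label{nss}
Some neighborhood of the identity in $\G$ contains no nontrivial subgroup.
\end{lem}

\begin{proof}
Otherwise there is a sequence of nontrivial subgroups $W$ for which
\[
\theta=\sup\{\angle_o(\xi,u\xi):u\in W,\ \xi\in\p X\}
\]
tends to $0$. For each, choose $u\in W$ and $\xi$ with $\angle_o(\xi,u\xi)\ge0.9\,\theta$, and define $\eta,p,q,Q$ as above. Put $p_i=p(u^i\xi)$. Then $p_0=0$, $|p_1|\ge\sin(0.9\,\theta)$, and $|p_1|,|p_2|\le\theta$.

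Fix $R\ge1$. For a unit vector $v\in e^\perp$ let $\eta_1$ satisfy $q(\eta_1)=R\theta v$. Then $q(u\eta_1)-q(u\eta)$ differs from $R\theta v$ by at most $2\theta$. The quantity
\[
(u\xi|\eta_1)_o+(\xi|\eta)_o-(u\xi|\eta)_o-(\xi|\eta_1)_o
\]
is the logarithm of a cross-ratio, so it is unchanged when $u$ is applied to all four points. Evaluating it before and after by Lemma \ref{expansion}, we find
\[
Q(p_1,R\theta v)=Q\big(p_2-p_1,\,q(u\eta_1)-q(u\eta)\big)+o(\theta^2).
\]
Thus $|Q(p_2-2p_1,v)|\lesssim\theta/R+o(\theta)$. Taking $v$ parallel to $p_2-2p_1$ and $R$ large, we get $|p_2-2p_1|\le\theta/2$ for small $\theta$. This is incompatible with $2|p_1|\ge2\sin(0.9\,\theta)$ and $|p_2|\le\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{discrete}]
By $(*)$ the group $\G$ is locally compact and acts properly on distinct triples. Since $\Gamma$ acts cocompactly on triples, it is a cocompact lattice in $\G$. So $\G$ is a nonamenable hyperbolic locally compact group. Modulo a compact normal subgroup $W$, such a group is either totally disconnected or a virtually connected adjoint simple Lie group of rank one \cite[Proposition 5.10]{CCMT}.

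Here $W$ is trivial. Indeed, suppose $u\in W$ moved the attracting point of some $\gamma\in\Gamma\setminus\{1\}$. Then $\gamma^{-k}u\gamma^k\in W$ would converge to a constant off one point, which contradicts compactness. Attracting points are dense, so $u$ is the identity.

If $\G$ is totally disconnected, it has arbitrarily small compact open subgroups. It is then discrete by Lemma \ref{nss}, and the cocompact subgroup $\Gamma$ has finite index.

Otherwise a finite index subgroup $\Gamma_0\le\Gamma$ is a cocompact lattice in $\G^\circ=\operatorname{Isom}(X_0)^\circ$, for a rank one symmetric space $X_0$. The function $\|u\|=\sup|\log|u'||$ on $\G$ is subadditive and bounded on compact sets. Hence $\tau(u)=\lim_k\|u^k\|/k$ is invariant under conjugation. For $\gamma\in\Gamma$ the number $\|\gamma\|$ is the distance from $o$ to $\gamma o$, so $\tau(\gamma)$ is the translation length of $\gamma$ in $X$.

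Fix a one-parameter group $a_t$ of unit speed transvections of $X_0$. Each $\gamma\in\Gamma_0\setminus\{1\}$ is conjugate to $ma_t$, where $t>0$ is its translation length in $X_0$ and $m$ lies in a compact group commuting with $a_t$. Thus $\tau(\gamma)=t\,\tau(a_1)$, and the marked length spectra of $X/\Gamma_0$ and $X_0/\Gamma_0$ are proportional. By Hamenst\"adt's theorem \cite{Ha99}, which builds on \cite{BCG95}, a closed negatively curved manifold of dimension at least three with the marked length spectrum of a locally symmetric one is isometric to it. So $M$ is locally symmetric, contrary to assumption.
\end{proof}

\begin{rem}\label{M discrete}
Suppose that $M$ and $N$ are not both locally symmetric and that $\M\neq\emptyset$. Then the M\"obius groups of $\p X$ and $\p Y$ are isomorphic as topological groups, so both are discrete. Consequently $\M$ is discrete, $[\G:\Gamma]<\infty$, and neither manifold is locally symmetric.
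\end{rem}

\section{Order preserving maps}\label{sec:order}

In this section $d$ and $d'$ are parabolic metrics on $E=\p X\setminus\{\omega\}$ and $E'=\p Y\setminus\{\omega'\}$, and $g:E\to E'$ is a homeomorphism. We say that $g$ \emph{preserves order at $s\in E$} if
\[
d(s,\eta)<d(s,\zeta)\ \Rightarrow\ d'(gs,g\eta)\le d'(gs,g\zeta).
\]
By Lemma \ref{no extrema}, each $\zeta\neq s$ is a limit of points farther from $s$. So points equidistant from $s$ have images equidistant from $gs$, and we may write
\begin{equation}\label{phi}
d'(gs,g\eta)=\varphi_s(d(s,\eta))
\end{equation}
with $\varphi_s:[0,\infty)\to[0,\infty)$ nondecreasing and onto. Spheres in $E'$ have empty interior, again by Lemma \ref{no extrema}. Therefore $\varphi_s$ is a homeomorphism.

\begin{prop}\label{everywhere}
If $g$ preserves order at every point, then it is a similarity. In particular it is the restriction of a M\"obius map.
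\end{prop}

\begin{proof}
We first show that $\varphi_s$ does not depend on $s$. Fix $r>0$ and put $\psi(s)=\varphi_s(r)$. By \eqref{phi} and properness, $\psi$ is continuous. Moreover $\psi(s)=\psi(s')$ whenever $d(s,s')=r$.

If $\psi$ is not constant, then $E$ is covered by two proper open subsets of the form $\{\psi<t_2\}$ and $\{\psi>t_1\}$. When a square is covered by two open sets, one of them contains a path joining opposite sides. By Lemma \ref{connect}(4), one of our two sets, say $V$, thus has a component $C$ with $\diam C>2r$. Any point $y$ within distance less than $r$ of $C$ is at distance exactly $r$ from some point of $C$, so $y\in V$. Since $E$ is locally connected, $C$ is both open and closed. Hence $V=E$, a contradiction. We may now write $\varphi=\varphi_s$.

Next we show that $\varphi$ is a power function. For $k\ge1$ and $(\nu,x)\in\p X\times X\cong T^1X$ put
\[
c_k(\nu,x)=\sup\{d_{\nu,x}(\xi_0,\xi_k):\ d_{\nu,x}(\xi_{i-1},\xi_i)<1\text{ for }1\le i\le k\}.
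\]
This function is $\Gamma$-invariant and lower semicontinuous. By \eqref{scale} it is constant on each leaf of the strong stable foliation. Every such leaf is dense in $T^1M$ \cite{An67}, so $c_k$ is a constant. Let $c_k'$ be the corresponding constant for $Y$.

By \eqref{scale}, the supremum of $d(\xi_0,\xi_k)$ over chains with steps less than $r$ is $c_kr$. The map $g$ takes these chains bijectively to the chains in $E'$ with steps less than $\varphi(r)$. Hence
\[
\varphi(c_kr)=c_k'\varphi(r)\qquad\text{for all }r>0.
\]
The numbers $t>0$ for which $\varphi(tr)/\varphi(r)$ is independent of $r$ form a closed subgroup of $(0,\infty)$, and this subgroup contains each $c_k$. We have $c_k\le c_{k+1}\le c_k+1$, and $c_k\to\infty$ because $E$ is connected and unbounded. So the ratios $c_{k+1}/c_k$ tend to $1$ and differ from $1$ infinitely often. The subgroup is therefore all of $(0,\infty)$, which gives $\varphi(r)=cr^\alpha$. Since $E$ and $E'$ have the same Hausdorff dimension, $\alpha=1$.
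\end{proof}

We also need to allow $g$ to be M\"obius on part of $E$. For this we use a fact from Smith theory \cite{Br60}: the fixed set of a nontrivial orientation preserving periodic homeomorphism of $\R^n$ has cohomological codimension at least two. It is therefore nowhere dense and separates no connected open set.

\begin{prop}\label{piecewise}
Assume that $M$ and $N$ are not both locally symmetric. Let $S\subset E$ be closed and nowhere dense. If $g$ preserves order at each point of $S$ and is locally M\"obius on $E\setminus S$, then $g$ is the restriction of a M\"obius map.
\end{prop}

\begin{proof}
For each component $D$ of $E\setminus S$ there is $F_D\in\M$ with $g=F_D$ on $\bar D$. We are done if some $D$ is dense, so assume that none is.

We claim that $F_D\omega=\omega'$ for every $D$. Suppose instead that $w=F_D^{-1}\omega'$ lies in $E$. The closed set $\p D\subset S$ separates $E\cong\R^n$. As $n\geq2$, it contains a continuum $C$ with two distinct points $s_1,s_2$. If $\eta\in D$ is close to $s_1$ and $\zeta\in D$ is close to $s_2$, then $d(\cdot,\eta)-d(\cdot,\zeta)$ changes sign on $C$. It thus vanishes at some $s\in C$. By \eqref{phi} we have $d'(gs,g\eta)=d'(gs,g\zeta)$, and \eqref{pole} yields $d(\eta,w)=d(\zeta,w)$. Varying $\eta$, we see that $d(\cdot,w)$ is constant on an open set. This contradicts Lemma \ref{no extrema} and proves the claim.

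Fix a component $D_0$ and let $g_0=F_{D_0}^{-1}\circ g$. This is an orientation preserving homeomorphism of $E$. Near each point of $E\setminus S$ it agrees with an element of the group $P$ of orientation preserving maps in $\G$ that fix $\omega$. By Remark \ref{M discrete}, $P\cap\Gamma$ has finite index in $P$. It is either trivial or generated by a hyperbolic isometry, whose second fixed point $\omega^*$ is then fixed by $P$. Accordingly $P$ acts properly discontinuously on $E_0=E$ or on $E_0=E\setminus\{\omega^*\}$.

Let $V$ be the set of points of $E_0\cap g_0^{-1}E_0$ with trivial stabilizer in $P$. It is obtained from $E$ by deleting at most two points and then a locally finite union of fixed sets of periodic maps. So $V$ is open, dense, and connected. The sets $\{\xi\in V:g_0\xi=u\xi\}$, for $u\in P$, are closed in $V$, pairwise disjoint, and locally finite. Their union is dense in $V$, and hence equals $V$. By connectedness one of them is all of $V$. Thus $g_0\in P$.
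\end{proof}

\section{Quasisymmetry near the singular set}\label{sec:qs}

The Baire category theorem will lead us to maps of the following type.

\begin{defn}\label{def:round}
Let $d$ be $\rho$ or a parabolic metric on $\p X$, and let $d'$ be a parabolic metric based at $\omega'\in\p Y$. Let $f$ be a homeomorphism from a ball $B_0=B_d(\xi_0,R_0)$ onto an open subset of $\p Y\setminus\{\omega'\}$, and let $S$ be closed in $B_0$. We say that $f$ is \emph{$K$-round along $S$} if it is locally M\"obius on $B_0\setminus S$ and, for all $s\in S$ and $\eta,\zeta\in B_0$,
\begin{equation}\label{round}
d(s,\eta)<d(s,\zeta)\ \Rightarrow\ d'(fs,f\eta)\le Kd'(fs,f\zeta).
\end{equation}
We will always require in addition that $S=B_0$ or that $d=\rho$.
\end{defn}

An embedding $f$ is \emph{$\vartheta$-quasisymmetric}, for a homeomorphism $\vartheta$ of $[0,\infty)$, if $d(x,y)\le td(x,z)$ implies $d'(fx,fy)\le\vartheta(t)d'(fx,fz)$. For an embedding of a connected doubling space into a doubling space it suffices to check the case $t=1$, and $\vartheta$ then depends only on the constants involved \cite[Theorem 10.19]{He01}.

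\begin{lem}\label{qs}
There is $\vartheta$, depending only on $M$ and $N$, such that every map that is $2$-round along some $S$ is $\vartheta$-quasisymmetric on some ball centered at $\xi_0$.
\end{lem}

\begin{proof}
We work so close to $\xi_0$ that all balls and paths below lie in a compact subset of $B_0$ and Lemma \ref{connect} applies to them. The letter $D$ denotes a component of $B_0\setminus S$. If there is one, then $d=\rho$. The boundary $\p D$ in $B_0$ is contained in $S$, and $f$ agrees on $\bar D$ with some $F\in\M$. The point $w=F^{-1}\omega'$ is not in $\bar D$, and \eqref{pole} holds.

\smallskip
\emph{Step 1: $j(\xi)\asymp j(\zeta)$ for $\xi,\zeta\in\bar D$.}
Put $\delta=d(\xi,w)$ and $R=d(\xi,\zeta)$. By symmetry it suffices to show that $R\le20C_0^2\delta$. Suppose not, and set $r=R/(3C_0)$.

Assume first that the annulus $\{r/C_0<d(\xi,\cdot)<C_0r\}$ contains a point $s\in\p D$. Then $d(s,\xi)<R/3<d(s,\zeta)$. So \eqref{round} and \eqref{pole} give
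\[
\frac{R}{3C_0^2\delta}\le\frac{d(s,\xi)}{\delta}\le\frac{2d(s,\zeta)}{d(\zeta,w)}\le\frac{8R/3}{R/2}<6,
\]
a contradiction.

The annulus therefore misses $\p D$. The connected set $D$ meets the sphere $\{d(\xi,\cdot)=r\}$, so it contains that sphere by Lemma \ref{connect}(3). Let $V$ be the component of $B(\xi,r)$ containing $\xi$. Then $\p V\subset D$, and $w\in V$ by Lemma \ref{connect}(2). The connected open sets $f(V)$ and $F(V)$ both have boundary $F(\p V)$. They intersect because $V$ meets $D$, so they coincide. But then $\omega'=Fw\in f(V)$, which is impossible.

It follows that there is a constant $c_D\asymp j^2$ with
\begin{equation}\label{cD}
d'(f\xi,f\zeta)\asymp c_Dd(\xi,\zeta)\qquad(\xi,\zeta\in\bar D).
\end{equation}

\smallskip
\emph{Step 2: doubling at points of $S$.}
For $s\in S$ let $\ell(s,r)=\sup\{d'(fs,f\eta):d(s,\eta)<r\}$. By \eqref{round},
\begin{equation}\label{ell}
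\ell(s,r)\le2d'(fs,f\zeta)\qquad\text{whenever }d(s,\zeta)\ge r.
\end{equation}
We claim that $\ell(s,2r)\lesssim\ell(s,r)$.

Let $d(s,\eta)<2r$, and join $s$ to $\eta$ by a path $\sigma$ in $B(s,2C_0r)$. There is $k\lesssim1$ such that this ball contains at most $k$ points that are $r/2$-separated. Put $r_i=r(1-i/(2k))$. We construct points $s_0=s,s_1,\dots$ of $S$, in order along $\sigma$.

Suppose $s_i$ is given. We stop if $d(s_i,\eta)<r_i$. Otherwise let $y$ be the last point of $\sigma$ with $d(s_i,y)=r_{i+1}$. If $y\in S$, put $y'=y$. If $y$ lies in a component $D$, let $y'$ be the last point of $\sigma$ in $\bar D$. In both cases
\begin{equation}\label{step}
d'(fs_i,fy')\lesssim\ell(s_i,r_i).
\end{equation}
This is clear if $d(s_i,y')<r_i$. If not, the connected set $\bar D$ contains a point $y''$ with $d(s_i,y'')=(r_i+r_{i+1})/2$. Then $d(y,y'')\ge r/(4k)$, and \eqref{cD} gives
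\[
d'(fy,fy')\lesssim c_Dr\lesssim d'(fy,fy'')\le2\ell(s_i,r_i),
\]
which proves \eqref{step}.

We stop if $y'=\eta$. Otherwise $y'\in S$, and we put $s_{i+1}=y'$. Since $d(s_i,s_{i+1})\ge r_{i+1}$, inequalities \eqref{ell} and \eqref{step} give $\ell(s_{i+1},r_{i+1})\lesssim\ell(s_i,r_i)$. From $s_{i+1}$ on, the path $\sigma$ avoids $B(s_i,r_{i+1})$. So the points $s_i$ are $r/2$-separated, and the construction stops within $k$ steps. Summing over the steps, we obtain $d'(fs,f\eta)\lesssim\ell(s,r)$, as claimed.

\smallskip
\emph{Step 3: if $d(x,y)\le d(x,z)=r$ then $d'(fx,fy)\lesssim d'(fx,fz)$.}
For $x\in S$ this follows from Step 2 and \eqref{ell}. Let $x$ lie in a component $D$. If $B(x,2C_0r)$ misses $\p D$, then $y,z\in D$ and \eqref{cD} applies.

Otherwise let $s\in\p D$ be nearest to $x$, so that $\tau=d(x,s)<2C_0r$. One of $x,z$ is at distance at least $r/2$ from $s$. By Step 2 and \eqref{ell},
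\[
d'(fx,fy)\le2\ell(s,(2C_0+1)r)\lesssim\ell(s,r/2)\lesssim d'(fs,fx)+d'(fx,fz).
\]
Since $d'(fs,fx)\asymp c_D\tau$, it remains to show that $c_D\tau\lesssim d'(fx,fz)$.

Write $fz=Fz'$. By Lemma \ref{connect}(2), every point outside $D$ is at distance at least $\tau/C_0$ from $x$. This applies to $w$. It also applies to $z'$ unless $z'\in D$, in which case $z'=z$ by injectivity of $f$. So both $d(x,w)$ and $d(x,z')$ are at least $\tau/(2C_0)$. From \eqref{pole} and the bound $d(z',w)\le d(x,z')+d(x,w)$ we get
\[
d'(fx,fz)\ge\tfrac12j(x)^2\min\{d(x,z'),d(x,w)\}\gtrsim c_D\tau .
\]
This completes Step 3. The lemma follows by applying the criterion recalled above to a small connected neighborhood of $\xi_0$.
\end{proof}

\section{The main theorems}\label{sec:main}

Until the proof of Theorem \ref{liouville} we assume that $M$ and $N$ are not both locally symmetric. Let $\vartheta$ be given by Lemma \ref{qs}, and let $d,d'$ be as in Definition \ref{def:round}. We say that $F\in\M$ is \emph{$\e$-close} to $f$ on a ball $B$ if $d'(f\xi,F\xi)\le\e\diam f(B)$ for all $\xi\in B$.

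We will magnify maps as well as balls. Let $f_m$ be $\vartheta$-quasisymmetric on $B_m=B(\xi_m,r_m)$, with $r_m\to0$. Magnify the balls $B_m$ by $\gamma_m\in\Gamma$. Magnify the balls of radius $\diam f_m(B_m)$ about $f_m\xi_m$ by $\lambda_m\in\Lambda$. By the Arzel\`a--Ascoli theorem, a subsequence of $g_m=\lambda_m^{-1}f_m\gamma_m$ converges on the limiting open unit ball to a quasisymmetric embedding $g$.

If $f_m$ is $\vartheta$-quasisymmetric on $B(\xi_m,mr_m)$, we obtain locally uniform convergence on all of $E$. The limit $g:E\to E'$ is then proper, being quasisymmetric. By invariance of domain it is a homeomorphism.

\begin{lem}\label{unique}
There is $\e_0>0$ such that, if $f$ is $\vartheta$-quasisymmetric on a ball $B$ of radius less than $\e_0$, then at most one $F\in\M$ is $\e_0$-close to $f$ on $B$.
\end{lem}

\begin{proof}
Magnify a sequence of counterexamples with $\e_0\to0$. We get $F_m\ne\tilde F_m$ in $\M$ that converge on an open set to the same embedding. By $(*)$ and Remark \ref{M discrete}, both sequences are constant along a subsequence. Their values agree on an open set, contradicting Lemma \ref{identity}.
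\end{proof}

\begin{prop}\label{local}
There is $K_0\in(1,2]$ such that every map that is $K_0$-round along some $S$ agrees with a M\"obius map near $\xi_0$.
\end{prop}

\begin{proof}
We run the following argument twice: first for maps with $S=B_0$, and then for maps with $d=\rho$.

Let $B_1$ be the ball given by Lemma \ref{qs}. We claim that for every $\e>0$ there is $m$ with this property: if $f$ is $(1+1/m)$-round along $S$, $r<1/m$, and $B(\xi,mr)\subset B_1$, then some $F\in\M$ is $\e$-close to $f$ on $B(\xi,r)$.

Suppose not, and magnify a sequence of counterexamples $(f_m,S_m,\xi_m,r_m)$. We obtain a homeomorphism $g:E\to E'$. We may assume that the sets $\gamma_m^{-1}S_m$ converge to a closed set $S_\infty\subset E$ in the sense of Kuratowski. By \eqref{round}, $g$ preserves order at each point of $S_\infty$. A point outside $S_\infty$ has a connected neighborhood on which $g_m$ agrees with a M\"obius map for all large $m$. By $(*)$, the map $g$ is therefore locally M\"obius on $E\setminus S_\infty$.

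In the first run $S_\infty=E$, and Proposition \ref{everywhere} shows that $g$ extends to some $F\in\M$. In the second run, the result of the first applies to $g$ on small balls in the interior of $S_\infty$. Hence $g$ is locally M\"obius off the nowhere dense set $\p S_\infty$, and Proposition \ref{piecewise} again shows that $g$ extends to some $F\in\M$. In either case $\lambda_mF\gamma_m^{-1}$ is $\e$-close to $f_m$ on $B(\xi_m,r_m)$ for large $m$. This contradiction proves the claim.

If $B'\subset B$ are small balls in $B_1$ with radii $r/2$ and $r$, quasisymmetry gives $\diam f(B)\le C\diam f(B')$, where $C\ge1$ depends only on $\vartheta$. Apply the claim with $\e=\e_0/C$, and put $K_0=1+1/m$. For each sufficiently small ball $B$ near $\xi_0$ we obtain $F_B\in\M$ that is $\e$-close to $f$ on $B$. For $B'\subset B$ as above, both $F_B$ and $F_{B'}$ are $\e_0$-close to $f$ on $B'$. So $F_B=F_{B'}$ by Lemma \ref{unique}.

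Now fix a small ball $B=B(\xi_0,r)$ and let $\xi\in B(\xi_0,r/2)$. By induction $F_{B(\xi,2^{-k}r)}=F_B$ for all $k\ge1$. Therefore
\[
d'(f\xi,F_B\xi)\le\e\diam f(B(\xi,2^{-k}r))\to0,
\]
and $f=F_B$ on $B(\xi_0,r/2)$. We take the smaller of the two constants $K_0$ produced by the two runs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Put $K=K_0^{1/3}$, and let $f$ be $K$-quasiconformal on $U$. For $i\ge1$ let $A_i$ be the set of $\xi\in U$ such that, for all $\eta,\zeta\in U$,
\[
\rho(\xi,\eta)<\rho(\xi,\zeta)<1/i\ \Rightarrow\ \rho'(f\xi,f\eta)\le K^2\rho'(f\xi,f\zeta).
\]
These sets are closed in $U$, and they cover $U$ because $H_f<K^2$.

Let $S\subset U$ be the closed set of points near which $f$ does not agree with any M\"obius map. Suppose that $S\ne\emptyset$. By the Baire category theorem there are $i$, a point $\xi_0\in S$, and a ball $B_0\subset U$ about $\xi_0$ of radius less than $1/(2i)$ with $S\cap B_0\subset A_i$.

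Choose a parabolic metric $d'$ based at a point $\omega'\ne f\xi_0$. After shrinking $B_0$ we may assume that $\omega'\notin f(B_0)$, and that the ratio $d'/\rho'$ varies by a factor of at most $K$ on pairs of points of $f(B_0)$. Then $f|_{B_0}$ is $K_0$-round along $S\cap B_0$. Proposition \ref{local} gives $\xi_0\notin S$, a contradiction.

Hence $f$ is locally M\"obius on the connected set $U$, and Lemma \ref{identity} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{commensurable}]
Theorem \ref{gap} provides some $F\in\M$. By Remark \ref{M discrete} neither manifold is locally symmetric, and both $\Gamma$ and $F^{-1}\Lambda F$ have finite index in $\G$. So does their intersection $\Gamma_0$. The function $\tau$ from the proof of Proposition \ref{discrete} is invariant under conjugation by the biLipschitz map $F$. Thus $X/\Gamma_0$ and $Y/F\Gamma_0F^{-1}$ have the same marked length spectrum.
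\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
By Theorem \ref{gap} only the case in which $X$ and $Y$ are both symmetric remains. We reduce it to the classical theorem.

For each $K>1$, the Baire category theorem gives a ball $B_0$ on which the conformal map $f$ is $K$-round along all of $B_0$. Let $K\to1$ and magnify. Lemma \ref{qs} and Proposition \ref{everywhere}, which make no assumption on symmetry, show that $\M\neq\emptyset$. So $X$ and $Y$ are homothetic \cite{Pa89b}, and hence isometric by our normalization.

In parabolic coordinates, $f$ is now a map between domains in the Iwasawa group of $X$. On this group the parabolic metric is a power of the Euclidean or Kor\'anyi gauge metric. Thus $f$ is locally quasisymmetric \cite{HK95}, and it is almost everywhere Pansu differentiable with invertible differential \cite{Pa89b}. Since $H_f=1$, the differential takes gauge spheres to gauge spheres, so it is a similarity on the horizontal layer. Therefore $f$ is $1$-quasiconformal in the analytic sense. Such a map is the restriction of the boundary map of an isometry \cite{Ge62,Re67,CC06,CO15}, and in particular of a M\"obius map.
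\end{proof}

\end{document}
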